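\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\la}{\langle} \newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim} \newcommand{\gs}{\gtrsim}
\newcommand{\R}{\mathbb{R}} \newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\al}{\alpha} \newcommand{\om}{\omega}
\newcommand{\lam}{\lambda} \newcommand{\ka}{\kappa}
\newcommand{\Hd}{{\dot H^1}}
\newcommand{\I}{\mathcal{I}} \newcommand{\Cr}{\mathcal{C}}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem} \newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition} \newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section} \numberwithin{thm}{section}

\begin{document}

\title[Large solutions of the cubic Dirac equation]{The cubic Dirac equation:\\ Large solutions bounded in $H^1(\R^3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
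We prove that a solution of the cubic Dirac equation in three space dimensions exists as long as its critical Sobolev norm stays bounded. In the massless case every such solution scatters. No smallness, symmetry or sign condition is imposed. The main ingredients are a substitute for the endpoint Strichartz norm which is suited to large data, and a rigidity theorem for solutions which emit no radiation.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sect:intro}
For $M\geq 0$, consider the cubic Dirac equation, or Soler model \cite{So},
\begin{equation}\label{eq:dirac}
(-i\gamma^\mu\partial_\mu+M)\psi=\la\gamma^0\psi,\psi\ra\psi,\qquad \psi:I\times\R^3\to\C^4 .
\end{equation}
For $M=0$ it is invariant under $\psi\mapsto\lam^{1/2}\psi(\lam t,\lam x)$, so the critical space is $\Hd(\R^3)$. The basic question is which solutions are global. The conservation laws give no direct answer: the charge $\|\psi\|_{L^2}^2$ lies a full derivative below the critical level, and the energy has no sign.

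Small solutions are well understood. Local well-posedness in $H^s$, $s>1$, is due to \cite{EV}. Scattering for small data was proved in \cite{MNO} for $s>1$, and in \cite{MNNO} for $s=1$ with additional angular regularity. At $s=1$ the endpoint Strichartz estimate $L^2_tL^\infty_x$ fails. Bejenaru and Herr \cite{BH} overcame this by combining adapted frames with the null structure, and obtained scattering for all small data in $H^1$ when $M>0$. The case $M=0$ is due to Bournaveas and Candy \cite{BC}.

Large global solutions are known in special regimes. These include solitary waves \cite{CV}, data close to the Majorana condition \cite{DO,CH1}, and solutions close to the non-relativistic limit \cite{CHN}. For the Dirac-Klein-Gordon system there is a scattering criterion in terms of a space-time norm \cite{CH2}.

For an equation whose conserved quantities are supercritical, the natural large data counterpart of the critical small data theorem is that a bound on the critical norm, however large, prevents blow-up. This is known for the Navier-Stokes equations \cite{ESS}, for certain defocusing Schr\"odinger and wave equations \cite{KM,KV}, and for radial focusing wave equations \cite{DKM1}. The proofs in the dispersive cases rely on a Morawetz inequality or on radial symmetry. Neither is at our disposal. Our main result is the following.

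\begin{thm}\label{thm:main}
Let $M\geq0$, and let $\psi$ be the maximal solution of \eqref{eq:dirac} on $[0,T_+)$ with $\psi(0)\in\Hd(\R^3)$. Assume that
\[
\sup_{0\leq t<T_+}\|\psi(t)\|_{\Hd}<\infty .
\]
Then $T_+=\infty$. If $M=0$, then $\psi$ scatters in $\Hd$ to a free solution as $t\to\infty$.

Moreover, every solution on an interval $I$ with $\|\psi\|_{L^\infty(I;\Hd)}\leq A$ satisfies
\begin{equation}\label{eq:L8}
\int_I\int_{\R^3}|\psi|^8\,dx\,dt\leq C(A)\,(1+M|I|).
\end{equation}
\end{thm}

Solutions are defined in Section \ref{sect:spaces}. They are locally uniform limits in $\Hd$ of $H^2$ solutions, so for small data they agree with those of \cite{BH,BC}. For data in $H^1$ the charge is conserved, and the hypothesis is just boundedness in $H^1$. For $M>0$ scattering fails in general, because of the solitary waves of \cite{CV}. The theorem does not decide whether the critical norm can become unbounded, and the proof gives no explicit value for $C(A)$.

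\begin{cor}\label{cor:main}
If $M=0$, the only maximal solution whose orbit is precompact in $\Hd$, modulo translations and scaling, is $\psi=0$. In particular there are no nontrivial travelling waves and no nontrivial time-periodic solutions in $\Hd$.
\end{cor}

Results excluding solitons and breathers, by virial methods and in other settings, can be found in \cite{HMM}.

We argue by contradiction and study a minimal counterexample, in the tradition of \cite{Bo,BG,KM}. There are three difficulties.

The first is to find a controlling norm which can be made small by subdividing time. We measure $\psi$ by its action, through a null form, on free $L^2$ waves. On a single interval the required bound is an estimate of Klainerman-Machedon type \cite{KlM}, which we prove by the plane wave argument of Tataru \cite{Ta}. We show that it is $\ell^4$-summable over disjoint intervals. This leads to a short local theory.

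The second is that low frequencies act on much higher ones at leading order, as they do for wave maps \cite{KS}. Hence profiles at different scales do not decouple, and at first our minimal solutions are only weakly compact. We show that they have finite charge and move strictly slower than light, and we deduce strong compactness and $H^2$ regularity from this. These steps use radiation fields \cite{LP}, in the spirit of the channels of energy of \cite{DKM1}; see \cite{CL} for non-radial non-radiative waves.

The third is the absence of a monotone quantity. We show instead that a minimal solution stays near a timelike line, and that some limit of its translates along this line is a travelling wave. A Pohozaev identity excludes such a wave. This step is related to the rigidity conjecture for the energy-critical wave equation \cite{DKM2}. We apply a Carleman estimate, of the kind used to exclude embedded eigenvalues \cite{Ag,KT2}, to the time derivative of the solution. The idea of proving stationarity by unique continuation from infinity appears in \cite{AS}.

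The paper is organized as follows. Section \ref{sect:lin} contains the linear estimates. In Section \ref{sect:spaces} we develop the local theory and reduce Theorem \ref{thm:main} to the massless case. Minimal solutions are constructed in Section \ref{sect:crit}. Their charge and speed are studied in Section \ref{sect:charge}, and their decay and regularity in Section \ref{sect:decay}. They are ruled out in Section \ref{sect:rigid}. The Carleman estimate is proved in Appendix \ref{app:carleman}.

\subsection{Notation}
We write $a\ls b$ for $a\leq Cb$, and $a\approx b$ for $a\ls b\ls a$. The Hermitian matrices $\beta=\gamma^0$ and $\al^j=\gamma^0\gamma^j$ anticommute pairwise and square to the identity. We set
\[
L=\partial_t+\al\cdot\nabla,\quad U(t)=e^{-t\al\cdot\nabla},\quad V(\psi)=\la\beta\psi,\psi\ra,\quad F(\psi)=iV(\psi)\beta\psi .
\]
Then \eqref{eq:dirac} reads $L\psi=F(\psi)-iM\beta\psi$. We write $Uf$ for the free wave $U(t)f$, and $\I h(t)=\int_{t_0}^tU(t-t')h(t')\,dt'$. The symmetric real trilinear form associated to $F$ is
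\[
F(a,b,c)=\tfrac i3\big(\re\la\beta a,b\ra\beta c+\re\la\beta b,c\ra\beta a+\re\la\beta c,a\ra\beta b\big).
\]
By $(\cdot,\cdot)$ and $(\cdot,\cdot)_{\Hd}$ we denote the real inner products of $L^2$ and $\Hd$. The symbol $\partial$ stands for any space-time derivative.

Let $B_R=B(0,R)$. We fix a smooth $0\leq\chi\leq1$ with $\chi=0$ on $B_1$ and $\chi=1$ outside $B_2$, and put $\chi_R=\chi(\cdot/R)$. By Hardy's inequality, multiplication by $\chi_R$ is uniformly bounded on $\Hd$. In particular $\|\chi_{R'}f\|_{\Hd}\ls\|\chi_Rf\|_{\Hd}$ for $R'\geq2R$. We pass to subsequences without changing notation. All arguments apply in both directions of time.

\section{Linear estimates}\label{sect:lin}
\subsection{Plane waves}
For $\om\in\Sp$ let $\Pi_\om=\frac12(I+\al\cdot\om)$. The \emph{profile} of $f\in\Hd$ is
\[
G_f(s,\om)=(2\pi)^{-3}\int_\R e^{is\sigma}\sigma^2\,\Pi_\om\hat f(\sigma\om)\,d\sigma,\qquad (s,\om)\in\R\times\Sp .
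\]
Polar coordinates and Plancherel's theorem give
\begin{equation}\label{eq:pw}
\begin{split}
U(t)f(x)&=\int_{\Sp}G_f(x\cdot\om-t,\om)\,d\om,\\
\|f\|_{\dot H^\gamma}&=2\pi\big\||\partial_s|^{\gamma-1}G_f\big\|_{L^2}.
\end{split}
\end{equation}
Every $G\in L^2(\R\times\Sp)$ with $G=\Pi_\om G$ is a profile, and $U(t)$ shifts profiles by $t$. Up to a constant, $G_f$ is $\Pi_\om\partial_s^2$ applied to the Radon transform of $f$. Hence, if $f$ is supported in $B_R$, then $G_f$ is supported in $|s|\leq R$. The profile of $(x\cdot\nabla+1)f$ is $\partial_s(sG_f)$, so
\begin{equation}\label{eq:dil}
\|(x\cdot\nabla+1)f\|_{L^2}=2\pi\|sG_f\|_{L^2}
\end{equation}
whenever the right hand side is finite.

For $a\in\C^4$ let $j(a)=(\la\al^ka,a\ra)_{k=1}^3$, so that $|j(a)|\leq|a|^2$. Free waves and solutions of \eqref{eq:dirac} satisfy $\partial_t|\phi|^2+\nabla\cdot j(\phi)=0$. This implies
\begin{equation}\label{eq:loc}
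\|\phi(t)\|_{L^2(B(y,R))}\leq\|\phi(t')\|_{L^2(B(y,R+|t-t'|))}.
\end{equation}
Testing the same identity with a function of $x\cdot\om-t$ gives, for $g\geq0$,
\begin{equation}\label{eq:flux}
2\iint g(x\cdot\om-t)\,|\Pi_{-\om}\phi|^2\,dx\,dt\leq\|g\|_{L^1(\R)}\|\phi(0)\|_{L^2}^2 .
\end{equation}

\subsection{Null structure}
For $a,b\in\C^4$ define
\[
a\wedge b=\big(|a|^2|b|^2-j(a)\cdot j(b)\big)^{1/2}=\big|(|b|^2-\al\cdot j(b))^{1/2}a\big| .
\]
This expression is symmetric, is a seminorm in each variable, and is at most $\sqrt2|a||b|$. We write $a\wedge\nabla\phi$ for $\sum_k a\wedge\partial_k\phi$.

\begin{lem}
For all $a,b,\phi,\zeta\in\C^4$,
\begin{equation}\label{eq:null}
|\la F(a,b,\phi),\zeta\ra|\ls(a\wedge\phi)(b\wedge\zeta)+(b\wedge\phi)(a\wedge\zeta).
\end{equation}
The same bound holds for each of the three summands of $F$.
\end{lem}
\begin{proof}
Assume that all four vectors have length one. Choose $\om$ with $(j(a)+j(b))\cdot\om=|j(a)+j(b)|$. Since $\beta\Pi_\om=\Pi_{-\om}\beta$,
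\[
|\la\beta a,b\ra|^2\leq2|\Pi_{-\om}a|^2+2|\Pi_{-\om}b|^2=2-|j(a)+j(b)|\leq2(a\wedge b)^2 .
\]
It remains to bound $(a\wedge b)(\phi\wedge\zeta)$ by the right hand side of \eqref{eq:null}. Let $e_a,e_b,e_\phi,e_\zeta$ be an orthonormal basis of $\R^4$. Associate to $a$ the point $2^{-1/2}\big(j(a),(1-|j(a)|^2)^{1/2}e_a\big)\in\R^7$, and likewise for $b,\phi,\zeta$. The six wedge products are the distances between these four points, so the claim is Ptolemy's inequality.
\end{proof}

\subsection{A divisible substitute for $L^2_tL^\infty_x$}
For an interval $I$ we set
\[
\|a\|_{K(I)}=\sup_{\|g\|_{L^2}\leq1}\|a\wedge Ug\|_{L^2(I\times\R^3)},\qquad
\|a\|_{X(I)}^4=\sup\sum_k\|a\|_{K(I_k)}^4 .
\]
The second supremum runs over finite families of disjoint intervals $I_k\subset I$. These norms are invariant under translations and under the scaling of the equation. They do not increase when $a$ is multiplied by a scalar function bounded by one. With respect to $I$, the quantity $\|a\|_{X(I)}$ is subadditive and $\|a\|^4_{X(I)}$ is superadditive. Clearly $\|a\|_X\ls\|a\|_{L^2_tL^\infty_x}$.

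\begin{thm}\label{thm:lin}
For all $f\in\Hd$ we have $\|Uf\|_{X(\R)}\ls\|f\|_{\Hd}$.
\end{thm}
\begin{proof}
If $a=\Pi_\om a$, then $j(a)=|a|^2\om$ and $(a\wedge b)^2=2|a|^2|\Pi_{-\om}b|^2$. Thus \eqref{eq:pw}, \eqref{eq:flux} and Minkowski's inequality give
\begin{equation}\label{eq:K}
\|Uf\|_{K(\R)}\leq\int_{\Sp}\|G_f(\cdot,\om)\|_{L^2_s}\,d\om\ls\|f\|_{\Hd}.
\end{equation}

Take disjoint intervals $I_1<\dots<I_n$ and free waves $\phi_k$ with $\|\phi_k(0)\|_{L^2}\leq1$. Put $m_k=1_{I_k}(|\phi_k|^2-\al\cdot j(\phi_k))^{1/2}$ and $T_k=m_kU(t)|\nabla|^{-1}$. By \eqref{eq:K}, each $T_k$ is bounded from $L^2_x$ to $L^2_{t,x}$. The kernel of $U(t)|\nabla|^{-2}$ is $(2\pi)^{-2}\int\Pi_\om\delta(x\cdot\om-t)\,d\om$, which is $O(|t|^{-1})$. Since $\|m_k(t)\|_{L^2}\ls1$, we get
\[
\|T_kT_l^*h(t)\|_{L^2}\ls1_{I_k}(t)\int_{I_l}\frac{\|h(t')\|_{L^2}}{|t-t'|}\,dt' .
\]
Split the indices into a left and a right half. By Hilbert's inequality, the two off-diagonal blocks of the matrix $(T_kT_l^*)$ have norm $O(1)$. By induction the whole matrix has norm $O(\log 2n)$. Therefore
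\[
\sum_{k=1}^n\|Uf\|_{K(I_k)}^2\ls\log(2n)\,\|f\|_{\Hd}^2 .
\]
In any disjoint family, the $n$-th largest of the numbers $\|Uf\|^2_{K(I_k)}$ is thus $\ls n^{-1}\log(2n)\|f\|_{\Hd}^2$. This sequence is square summable.
\end{proof}

\begin{lem}\label{lem:disp}
Let $f_n$ be bounded in $L^2$, with Fourier supports in a fixed annulus. If $\|Uf_n\|_{L^\infty_{t,x}}\to0$, then $\|Uf_n\wedge\nabla Uf_n\|_{L^2_{t,x}}\to0$.
\end{lem}
\begin{proof}
Write $f_n=\sum_\ka f_{n,\ka}$ by multiplying the profile by a smooth partition of unity adapted to caps $\ka\subset\Sp$ of diameter $\theta$. By \eqref{eq:K} we have $\|Uf_{n,\ka}\|_K\ls\theta\|f_{n,\ka}\|_{\Hd}$. Hence the pairs of neighbouring caps contribute $O(\theta)$ in total.

For separated caps we use Wolff's theorem \cite{Wo}: the product of two $L^2$ waves with frequencies in a fixed annulus and separated directions of propagation lies in $L^p(\R^{1+3})$ for every $p>3/2$. Thus $|Uf_{n,\ka}||\nabla Uf_{n,\ka'}|$ is bounded in $L^{7/4}$. It tends to zero in $L^\infty$, hence in $L^2$. Now let $\theta\to0$.
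\end{proof}

\section{Function spaces and local theory}\label{sect:spaces}
For $\gamma\in\{0,1\}$ let $S^\gamma(I)$ be the space of $\psi\in C(I;\dot H^\gamma)$ for which the norm
\[
\|\psi\|_{L^\infty\dot H^\gamma}+\sup_{t_0<\dots<t_n}\Big(\sum_k\|U(-t_k)\psi(t_k)-U(-t_{k-1})\psi(t_{k-1})\|_{\dot H^\gamma}^{4/3}\Big)^{3/4}
\]
is finite. It is enough to require weak continuity here, since a function of finite $4/3$-variation has strong one-sided limits.

\begin{lem}
On any interval the following estimates hold:
\begin{align}
\|a\wedge\phi\|_{L^2}&\ls\|a\|_X\|\phi\|_{S^0},\label{eq:bil}\\
\|\psi\|_X&\ls\|\psi\|_{S^1}^{8/9}\|\psi\|_{L^\infty\Hd}^{1/9},\label{eq:XS}\\
\||\nabla|^{\gamma-2/q}\psi\|_{L^q_tL^r_x}&\ls\|\psi\|_{S^\gamma},\qquad \tfrac1q+\tfrac1r=\tfrac12,\ q>2,\label{eq:str}\\
\|\I F(a,b,\phi)\|_{S^0}&\ls\|a\|_X\|b\wedge\phi\|_{L^2}+\|b\|_X\|a\wedge\phi\|_{L^2}.\label{eq:tri}
\end{align}
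\end{lem}
\begin{proof}
We use the embedding $V^{3/2}\subset U^2$, see \cite{KT1} and \cite[Corollary 2.6]{HHK}. It says that a continuous Hilbert space valued function of finite $3/2$-variation is a combination of step functions $\sum_k1_{I_k}f_k$ with $\sum_k\|f_k\|^2\leq1$. The $\ell^1$ norm of the coefficients is controlled by the sup norm plus the $3/2$-variation.

For $\sum_k1_{I_k}Uf_k$, the left hand sides of \eqref{eq:bil}--\eqref{eq:str} are bounded by the $\ell^2$ sum of the corresponding quantities for the waves $Uf_k$. So these three estimates follow from the definition of $K$, Theorem \ref{thm:lin}, and the Strichartz estimates for the wave equation. For \eqref{eq:XS} we also interpolate the $3/2$-variation between the $4/3$-variation and the sup norm.

By \eqref{eq:null} and duality, for every interval $J$,
\begin{align*}
&\Big\|\int_JU(-t)F(a,b,\phi)\,dt\Big\|_{L^2}\\
&\qquad\ls\|a\|_{K(J)}\|b\wedge\phi\|_{L^2(J\times\R^3)}+\|b\|_{K(J)}\|a\wedge\phi\|_{L^2(J\times\R^3)} .
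\end{align*}
Now \eqref{eq:tri} follows from H\"older's inequality, as $\frac14+\frac12=\frac34$.
\end{proof}

Together with the Leibniz rule we obtain
\begin{equation}\label{eq:tri2}
\begin{split}
\|\I F(a,b,\phi)\|_{S^0}&\ls\|a\|_X\|b\|_X\|\phi\|_{S^0},\\
\|\I F(\psi_1,\psi_2,\psi_3)\|_{S^1}&\ls\sum_{\{i,k,l\}=\{1,2,3\}}\|\psi_i\|_X\|\psi_k\|_X\|\psi_l\|_{S^1}.
\end{split}
\end{equation}
If $\psi\in S^1(I)$, then $\|\psi\|_{X(J)}\to0$ as $J$ shrinks to a point. To see this, subtract a free wave with Schwartz data and use \eqref{eq:XS}. Hence $\|\psi\|_{X(J)}$ depends continuously on $J$. By superadditivity, $I$ can be cut into at most $1+\eps^{-4}\|\psi\|_{X(I)}^4$ intervals on which $\|\psi\|_X\leq\eps$.

A \emph{solution} on $I$ is a distributional solution of \eqref{eq:dirac} which belongs to $S^1(J)$ for every compact $J\subset I$.

\begin{pro}\label{pro:loc}
{\rm i)} Let $M\geq0$. For each $f\in\Hd$ there is a unique maximal solution with $\psi(t_0)=f$. If $t_0\in I$ and $\|f\|_{\Hd}+\|\psi\|_{X(I)}+M|I|\leq D$, then $\|\psi\|_{S^1(I)}\leq C(D)\|f\|_{\Hd}$. Consequently $\|\psi\|_{X([t_0,T_+))}<\infty$ implies $T_+=\infty$, and it implies scattering if $M=0$.

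In the remaining parts let $M=0$.

{\rm ii)} There is $\eps_0>0$ such that for $\|f\|_{\Hd}\leq2\eps_0$ the solution is global and $\|\psi\|_{S^1(\R)}\ls\|f\|_{\Hd}$.

{\rm iii)} If $\psi,\tilde\psi$ are solutions with $S^1(I)$ norms at most $D$, then
\begin{align*}
\|\psi-\tilde\psi\|_{S^\gamma}&\leq C(D)\|\psi(t_0)-\tilde\psi(t_0)\|_{\dot H^\gamma},\qquad\gamma=0,1,\\
\|\nabla\psi\|_{S^1}&\leq C(D)\|\psi(t_0)\|_{\dot H^2}.
\end{align*}
If the data agree outside $B(y,R)$, then $\psi(t)=\tilde\psi(t)$ outside $B(y,R+|t-t_0|)$.

{\rm iv)} Let $Ly=F(y)+h$ and $\|y\|_{S^1(I)}\leq D$. If $\|f-y(t_0)\|_{\Hd}+\|\I h\|_{S^1(I)}\leq\eps\leq\eps(D)$, then the solution with data $f$ exists on $I$ and $\|\psi-y\|_{S^1(I)}\leq C(D)\eps$.
\end{pro}
\begin{proof}
Consider an interval $J$ and the set of functions with $S^1(J)$ norm at most $D$ and $X(J)$ norm at most $\delta$. By \eqref{eq:tri2}, on this set $\|\I F(\psi)\|_{S^1}\ls\delta^2\|\psi\|_{S^1}$, and $\I F$ has Lipschitz constant $O(\delta D)$ in $S^1$. The mass term has Lipschitz constant $O(M|J|)$. The contraction principle, in a small ball around the free wave, gives local existence, uniqueness and ii).

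The bound in i), part iv), and part iii) with $\gamma=1$ follow by cutting $I$ into a bounded number of such intervals and using a continuity argument on each. The $\dot H^2$ bound follows by comparing $\psi$ with its translates. A bound in $S^1(I)$ implies that $U(-t)\psi(t)$ converges at the ends of $I$, which gives the last claim of i).

Finally, $w=\psi-\tilde\psi$ solves the linear equation
\[
Lw=F(\psi,\psi,w)+F(\psi,\tilde\psi,w)+F(\tilde\psi,\tilde\psi,w).
\]
If $w(t_0)\in L^2$, then $w\in S^0$ locally in time, because the right hand side is in $L^\infty L^2$. On each subinterval, \eqref{eq:tri2} shows that $w$ is the limit in $S^0$ of its Picard iterates. This gives the case $\gamma=0$ and the support property.
\end{proof}

Let $\Lambda(A)$ be the supremum of $\|\psi\|_{X(I)}$ over all compact intervals $I$ and all solutions of the massless equation with $\|\psi\|_{L^\infty(I;\Hd)}\leq A$.

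\begin{thm}\label{thm:X}
We have $\Lambda(A)<\infty$ for every $A>0$.
\end{thm}

The rest of the paper proves this theorem. First we deduce the main results from it.

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
Let $\|\psi\|_{L^\infty(I;\Hd)}\leq A$ and $D=\Lambda(A+1)+2$. Suppose that $J\subset I$ is compact, $M|J|\leq\eps\leq1$ and $\|\psi\|_{X(J)}=D$. Then $\|\psi\|_{S^1(J)}\leq C(A)$ and $\|\I(M\beta\psi)\|_{S^1(J)}\ls\eps A$. If $\eps=\eps(A)$ is small, Proposition \ref{pro:loc} iv) yields a massless solution on $J$ with $\Hd$ norm at most $A+1$ and $X$ norm at least $D-1$. This is impossible.

Hence $\|\psi\|_{X(J)}\leq D$ whenever $M|J|\leq\eps(A)$. Global existence and scattering follow from Proposition \ref{pro:loc} i). The bound \eqref{eq:L8} follows from \eqref{eq:str} with $q=8$ and Sobolev embedding.

In the situation of the corollary, $\psi$ scatters, so $\|\psi(t)\|_{L^6}\to0$. By compactness $\|\psi(t)\|_{\Hd}\to0$, and then $\psi=0$ by Proposition \ref{pro:loc} ii).
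\end{proof}

\section{Minimal solutions}\label{sect:crit}
From now on $M=0$, and we assume for a contradiction that
\[
A_c=\sup\{A:\Lambda(A)<\infty\}<\infty .
\]
Constants may depend on $A_c$. Let $\Cr$ be the set of global solutions $u$ with $\|u\|_{L^\infty\Hd}\leq A_c$ whose $X$ norm is infinite on both half-lines. A sequence of solutions $\psi_n$ on $[0,T_n]$ is called \emph{critical} if
\[
\limsup_n\|\psi_n\|_{L^\infty\Hd}\leq A_c,\qquad\|\psi_n\|_{X([0,T_n])}\to\infty .
\]
By Proposition \ref{pro:loc} iv), a critical sequence remains critical, on shorter intervals, if its data are changed by $o(1)$ in $\Hd$.

\begin{pro}\label{pro:ps}
Let $\psi_n$ be critical in both time directions, and let $\|e^{\Delta}\psi_n(0)\|_{\Hd}=\eps_0$. After spatial translations and along a subsequence, the following hold.

{\rm i)} For each $T$, the $\psi_n$ with $n$ large are defined on $[-T,T]$ and are bounded in $X([-T,T])$.

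{\rm ii)} There is $u\in\Cr$ such that $\psi_n(t)\rightharpoonup u(t)$ in $\Hd$ for every $t$.

{\rm iii)} $\lim_{R\to\infty}\limsup_n\|\chi_R\psi_n(0)\|_{\Hd}=0$.
\end{pro}

Strong convergence is not claimed: at this stage part of the norm might escape to high frequencies. The proof rests on two lemmas. The first says that a critical sequence cannot contain a free wave which does not interact with it.

\begin{lem}\label{lem:A}
For each $c>0$ there is $D=D(c)$ for which the following situation is impossible. The $\psi_n$ are solutions on compact intervals $J_n$, with $\limsup\|\psi_n\|_{L^\infty\Hd}\leq A_c$ and $\|\psi_n\|_{X(J_n)}=D$. The $z_n$ are free waves with $\|z_n(0)\|_{\Hd}\leq1$ and
\begin{equation}\label{eq:nonint}
\|z_n\|_{X(J_n)}+\|\psi_n\wedge\nabla z_n\|_{L^2(J_n\times\R^3)}\to0 ,
\end{equation}
and $p_n:=(\psi_n(t_n),z_n(t_n))_{\Hd}\geq c$ for some $t_n\in J_n$.
\end{lem}
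\begin{proof}
We may assume that $\|z_n(0)\|_{\Hd}=1$ and $c\leq A_c$. By \eqref{eq:null}, \eqref{eq:bil} and \eqref{eq:nonint}, the function $(\psi_n,z_n)_{\Hd}$ varies by $o(1)$ on $J_n$. So $y_n=\psi_n-p_nz_n$ satisfies $\|y_n\|^2_{L^\infty\Hd}\leq A_c^2-c^2+o(1)$.

Moreover $\I(F(\psi_n)-F(y_n))\to0$ in $S^1(J_n)$. Indeed, after one differentiation, the term $F(\psi_n,\psi_n,\partial_kz_n)$ is handled by \eqref{eq:tri}. Every other term contains an undifferentiated factor $z_n$ and is handled by \eqref{eq:tri2}. Proposition \ref{pro:loc} iv) now gives $D\leq\Lambda((A_c^2-c^2/2)^{1/2})$. We choose $D$ larger than this number.
\end{proof}

\begin{lem}\label{lem:B}
Let $\psi_n$ be critical, and let $\psi_n(0)=f_n+h_n+o(1)$ in $\Hd$, where $f_n$ is bounded and $\|f_n\|_{\dot H^2}\|h_n\|_{L^2}\to0$. If the solutions $u_n$ with data $f_n$ are bounded in $X([0,\infty))$, then $f_n\to0$ in $\Hd$.
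\end{lem}
\begin{proof}
We may drop the $o(1)$ term. If the claim fails, then $\|u_n(t)\|_{\Hd}\geq2c>0$ for all $t\geq0$ along a subsequence, by Proposition \ref{pro:loc} i). Starting at $t=0$, take $k_n$ consecutive intervals on each of which $\|\psi_n\|_X=D(c)$. If $k_n\to\infty$ slowly enough, then Proposition \ref{pro:loc} iii) gives
\[
\|\nabla u_n\|_{S^1}\|\psi_n-u_n\|_{S^0}\to0
\]
on their union. On one of these intervals, $J_n$, we have $\|u_n\|_{X(J_n)}\ls k_n^{-1/4}$. There $u_n$ differs from a free wave by $o(1)$ in $S^1$, and by \eqref{eq:bil}
\[
\|\psi_n\wedge\nabla u_n\|_{L^2}\ls\|u_n\|_X\|u_n\|_{S^1}+\|\nabla u_n\|_X\|\psi_n-u_n\|_{S^0}\to0 .
\]
Also $(\psi_n,u_n)_{\Hd}=\|u_n\|_{\Hd}^2+o(1)$ on $J_n$. After normalizing the free wave we contradict Lemma \ref{lem:A}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:ps}]
\underline{Step 1: Low frequencies.} Choose a subsequence along which the $\Hd$ norm of the part of $\psi_n(0)$ with $|\xi|\leq2^k$ converges for every $k\in\mathbb Z$. If $R_n\to\infty$ slowly enough, then
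\[
\psi_n(0)=f_n^-+f_n+h_n+o(1),
\]
where the three terms are the parts of $\psi_n(0)$ with $|\xi|\leq R_n^{-2}$, with $R_n^{-1}\leq|\xi|\leq R_n$, and with $|\xi|\geq R_n^2$. In addition, the part of $f_n$ outside $R^{-1}\leq|\xi|\leq R$ tends to zero in $\Hd$ if first $n\to\infty$ and then $R\to\infty$.

We have $\|f_n^-\|_{\Hd}\leq\eps_0+o(1)$. By Proposition \ref{pro:loc} ii) and Lemma \ref{lem:B}, $f_n^-\to0$. It follows that $\liminf\|f_n\|_{\Hd}\geq\eps_0$.

We record a consequence. Let $\psi_n$ be bounded in $X(I_n)$, where $0\in I_n$, and let $J_n\subset I_n$. Let $z_n=U(t-s_n)\varphi(\cdot-x_n)$ with a Schwartz function $\varphi$. Then
\begin{equation}\label{eq:far}
\eqref{eq:nonint}\text{ holds if }\operatorname{dist}(s_n,J_n)\to\infty .
\end{equation}
Indeed, $\|z_n\|_{L^2_tL^\infty_x}+\|\nabla z_n\|_{L^4_{t,x}}\to0$ on $J_n$. For each $\eps>0$ and large $n$, $\psi_n$ is within $\eps$ in $S^1(I_n)$ of a solution whose data are bounded in $H^1$ by $C(\eps)$. That solution is bounded in $L^4_{t,x}$ by Proposition \ref{pro:loc} iii) and \eqref{eq:str}, and the difference contributes $O(\eps)$ by \eqref{eq:bil}.

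\underline{Step 2: A nonzero weak limit.} Suppose that $\|UPf_n\|_{L^\infty_{t,x}}\to0$ for every smooth frequency cutoff $P$ to an annulus. Then $\|Uf_n\wedge\nabla Uf_n\|_{L^2}\to0$ by Lemma \ref{lem:disp} and \eqref{eq:K}. By \eqref{eq:tri} and Proposition \ref{pro:loc} iv), the solutions with data $f_n$ are bounded in $X(\R)$. This contradicts Lemma \ref{lem:B}.

Hence there are a Schwartz function $\varphi$ and points $(s_n,x_n)$ with
\[
(\psi_n(0),U(-s_n)\varphi(\cdot-x_n))_{\Hd}\geq c>0,\qquad\|\varphi\|_{\Hd}=1 .
\]
If $s_n\to-\infty$, then \eqref{eq:far} contradicts Lemma \ref{lem:A} on an interval starting at $0$. If $s_n\to+\infty$, we use an interval ending at $0$. So $s_n$ is bounded, and after a translation $\psi_n(0)\rightharpoonup f\neq0$.

\underline{Step 3: Proof of i).} Fix $T$. By Rellich's theorem and \eqref{eq:loc}, the $L^2$ norm of $\psi_n(t)$ on a fixed ball is bounded below for $|t|\leq T$. So there is $c>0$ such that every weak limit of $\psi_n(t_n)$ with $|t_n|\leq T$ has $\Hd$ norm greater than $c$.

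Suppose that the $X$ norm of $\psi_n$ is unbounded on the part of $[-T,T]$ where it is defined. Then there are subintervals $J_n$ with $\|\psi_n\|_{X(J_n)}=D(c)$ and $|J_n|\to0$. Take $t_n\in J_n$ and a normalized Schwartz function $\varphi$ with $(\psi_n(t_n),\varphi)_{\Hd}\geq c$. Since $|J_n|\to0$, the waves $z_n=U(t-t_n)\varphi$ satisfy \eqref{eq:nonint}. This contradicts Lemma \ref{lem:A} and proves i).

Now $\psi_n$ is bounded in $S^1([-T,T])$ and $\partial_t\psi_n$ is bounded in $L^\infty L^2$. A subsequence converges in $C_tL^3_{loc}$, and weakly in $\Hd$ at each time. The limit $u$ solves the equation and lies in $S^1([-T,T])$ by lower semicontinuity. So $u$ is the solution with data $f$, it is global, and $\|u\|_{L^\infty\Hd}\leq A_c$.

\underline{Step 4: Proof of iii).} Apply the selection of Step 1 in physical space to the densities $|\nabla\psi_n(0)|^2+|x|^{-2}|\psi_n(0)|^2$. This gives $\psi_n(0)=g_n+g_n'+o(1)$, where $g_n$ satisfies iii), $g_n\rightharpoonup f$, and the distance between the supports of $g_n$ and $g_n'$ tends to infinity. Suppose that $\liminf\|g_n'\|_{\Hd}>0$.

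Fix $T$ and let $n$ be large. By i), the solution with data $g_n+g_n'$ is $\psi_n+o(1)$ in $S^1([-T,T])$. By \eqref{eq:loc} and uniqueness, it is the sum of the solutions with data $g_n$ and $g_n'$, whose supports are disjoint. By Proposition \ref{pro:loc} ii), both have $\Hd$ norm at least $c>0$ at all times, with $c$ independent of $T$. Hence both have norm at most some $A'<A_c$, and
\[
\limsup_n\|\psi_n\|_{X([-T,T])}\leq2\Lambda(A')\quad\text{for all }T .
\]
By Fatou's lemma $\|u\|_{X(\R)}<\infty$, so $u$ scatters to a nonzero free wave. We can therefore find a normalized Schwartz function $\varphi$ and times $t_n\to\infty$ such that $\|\psi_n\|_{X([0,t_n])}$ is bounded and $(\psi_n(t_n),U(t_n)\varphi)_{\Hd}\gs1$. Now \eqref{eq:far} contradicts Lemma \ref{lem:A} on an interval starting at $t_n$. This proves iii).

\underline{Step 5: Proof of ii).} By iii) and Rellich's theorem, $\psi_n(0)=f+h_n+o(1)$ with $\|h_n\|_{L^2}\to0$. Let $f_n$ now be the part of $f$ with $|\xi|\leq N_n$, where $N_n\to\infty$ and $N_n\|h_n\|_{L^2}\to0$. If $u$ had finite $X$ norm on a half-line, the solutions with data $f_n$ would be bounded in $X$ there. Lemma \ref{lem:B} would then give $f=0$. Hence $u\in\Cr$.
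\end{proof}

Since $\Lambda(A)=\infty$ for $A>A_c$, there are sequences which are critical in both directions. Their data have norm greater than $2\eps_0$, so the normalization in Proposition \ref{pro:ps} can be achieved by scaling. Thus $\Cr\neq\emptyset$.

For $u\in\Cr$ define the continuous function $\lam(t)>0$ by
\[
\|e^{\lam(t)^2\Delta}u(t)\|_{\Hd}=\eps_0,
\]
and let $x(t)$ maximize $y\mapsto\|u(t)\|_{L^2(B(y,\lam(t)))}$. Proposition \ref{pro:ps} applies to every sequence of rescaled translates of elements of $\Cr$. Arguing by contradiction we obtain, uniformly in $u\in\Cr$ and $t\in\R$,
\begin{align}
&\|u(t)\|_{L^2(B(x(t),\lam(t)))}\gs\lam(t),\label{eq:a}\\
&\|\chi_{R\lam(t)}(\cdot-x(t))u(t)\|_{\Hd}\to0\quad\text{as }R\to\infty,\label{eq:b}\\
&\|u\|_{X([t-T\lam(t),t+T\lam(t)])}\leq C(T).\label{eq:c}
\end{align}
Since $\|u\|_X$ is infinite on both half-lines, \eqref{eq:c} implies $\lam(t)=o(|t|)$ as $|t|\to\infty$. By \eqref{eq:b} and Proposition \ref{pro:loc} ii) and iii), $u(t)$ is small in $L^6$ outside $B(x(t'),C\lam(t')+|t-t'|)$. With \eqref{eq:a} this gives
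\begin{equation}\label{eq:lip}
|x(t)-x(t')|\leq|t-t'|+C(\lam(t)+\lam(t')).
\end{equation}

\section{Charge and speed}\label{sect:charge}
Let $\Cr_1$ be the set of $u\in\Cr$ with $\|u(t)\|_{L^2}=1$ for all $t$.

\begin{pro}\label{pro:charge}
The set $\Cr_1$ is not empty. There are $v_0<1$ and $T_0>0$ such that all $u\in\Cr_1$ satisfy $\lam(t)\approx1$, $\|u(t)\|_{\dot H^{-1/4}}\ls1$, and
\begin{align}
&\int_t^{t+T_0}\int_{B(x(t),T_0)}|V(u)|\,dx\,dt'\gs1,\label{eq:V}\\
&|x(t)-x(t')|\leq v_0|t-t'|+C .\label{eq:sub}
\end{align}
\end{pro}

We first express the fact that elements of $\Cr$ do not radiate. Let $E_R^\pm$ be the orthogonal projection in $\Hd$ which multiplies the profile by $1_{\pm s>2R}$.

\begin{lem}\label{lem:norad}
Let $u\in\Cr$ and $\|\chi_Ru(0)\|_{\Hd}\leq\eps_0$. Let $z$ be the solution with data $\chi_Ru(0)$. Then
\[
E_R^\pm u(0)=E_R^\pm z(0)=-E_R^\pm\int_0^{\pm\infty}U(-t)F(z)\,dt .
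\]
\end{lem}
\begin{proof}
The first equality holds because $u(0)-z(0)$ is supported in $B_{2R}$. Let $\varphi=E_R^+\varphi$ and $t\geq0$. By \eqref{eq:pw}, $U(t)\varphi$ is supported in $|x|\geq2R+t$, where $z=u$. So $(z(t),U(t)\varphi)_{\Hd}=(u(t),U(t)\varphi)_{\Hd}$.

The gradient of a free wave tends to zero in $L^2$ on balls of radius $o(t)$. This is clear for data in $C_c^\infty$, and it follows in general by density. By \eqref{eq:b} and $\lam(t)=o(t)$, the above pairing tends to zero. Now apply Duhamel's formula.
\end{proof}

\begin{lem}\label{lem:tail}
For $u\in\Cr$ and $t\in\R$ we have, with $\lam=\lam(t)$,
\begin{equation}\label{eq:tail}
G_{u(t)}(s,\om)=G_{r(t)}(s,\om)+\lam^{-1}1_{[0,\lam]}(s-x(t)\cdot\om)\,g_t(\om),
\end{equation}
where $\|g_t\|_{L^2(\Sp)}\ls\lam^{1/2}$ and $\|r(t)\|_{\dot H^\gamma}\ls\lam^{1-\gamma}$ for $-\frac14\leq\gamma\leq1$.
\end{lem}

By \eqref{eq:pw}, it follows that $\|u(t)\|_{\dot H^{3/4}}\ls\lam^{1/4}$, and that $u(t)\in L^2$ if and only if $g_t=0$.

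\begin{proof}
Normalize $t=0$, $\lam=1$, $x(0)=0$. Fix a small $\eps$, and use \eqref{eq:b} to fix $R$ with $\|\chi_Ru(0)\|_{\Hd}\leq\eps$. Let $z$ be as in Lemma \ref{lem:norad}. For the solution of the linear problem $L\phi=iV(z)\beta\phi$, $\phi(0)=f$, put
\[
N^\pm f=\int_0^{\pm\infty}U(-t)\,iV(z)\beta\phi\,dt .
\]
The bounds \eqref{eq:tri2} hold for each summand of $F$. Hence $\|\phi\|_{S^\gamma}\ls\|f\|_{\dot H^\gamma}$ and $\|N^\pm f\|_{\dot H^\gamma}\ls\eps^2\|f\|_{\dot H^\gamma}$ for $\gamma=0,1$. By \eqref{eq:str} and interpolation,
\[
\|N^\pm f\|_{\dot H^{7/12}}\ls\eps^2\|f\|_{\dot H^{7/12}},\qquad\|\phi\|_{L^{24/7}_tL^{24/5}_x}\ls\|f\|_{\dot H^{7/12}} .
\]
Lemma \ref{lem:norad} says that
\[
(I+E_R^+N^++E_R^-N^-)z(0)=(I-E_R^+-E_R^-)z(0).
\]
The right hand side has a compactly supported profile, so it is bounded in $\dot H^{7/12}$. The indicator function of a half-line is a multiplier on $\dot H^\sigma(\R)$ for $|\sigma|<\frac12$. Hence $E_R^\pm$ is bounded on $\dot H^{7/12}$, uniformly in $R$. A Neumann series in $\dot H^{7/12}\cap\Hd$ gives $\|z(0)\|_{\dot H^{7/12}}\ls1$.

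It follows that $F(z)$ is bounded in $L^{8/7}_tL^{8/5}_x$. By the dual of the Strichartz estimate with $q=8$, $N^\pm z(0)$ is bounded in $\dot H^{-1/4}\cap\Hd$. Its profile is therefore $\partial_s\Gamma^\pm$, with $\Gamma^\pm$ bounded in $Y=(\dot H^{-1/4}\cap H^1)(\R;L^2(\Sp))$.

Cutting off $-\Gamma^\pm$ smoothly to $\pm s>0$ and adding, we find $\Gamma$ bounded in $Y$ such that $G_{u(0)}-\partial_s\Gamma$ is supported in $|s|\leq2R$. Let $g_0$ be the integral of this difference in $s$. After subtracting $1_{[0,1]}(s)g_0$, what remains is the derivative of a compactly supported element of $Y$. This proves \eqref{eq:tail}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:charge}]
We first find $u\in\Cr$ with $\lam\leq1$ on a half-line. Take any element of $\Cr$. If $\lam$ is bounded on $(-\infty,0]$, we rescale. Otherwise choose $t_n\to-\infty$ with $\lam(t_n)=\max_{[t_n,0]}\lam$, rescale at $t_n$, and apply Proposition \ref{pro:ps}. Since $|t_n|/\lam(t_n)\to\infty$, the limit satisfies $\|e^\Delta u(t)\|_{\Hd}\leq\eps_0$ for $t\geq0$, that is, $\lam(t)\leq1$. The two time directions are treated alike, so assume that $\lam\leq1$ on $[0,\infty)$ and $x(0)=0$.

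We claim that $g_0=0$. Let $\Phi\in C_c^\infty(-2,2)$ equal one on $[-1,1]$, and let $\varphi_R$ have the profile $\Phi(s/R)g_0(\om)$. Then $\|\varphi_R\|_{\dot H^\gamma}\ls R^{3/2-\gamma}$ for $\gamma\geq1$. The function $p(t)=(u(t),U(t)\varphi_R)_{\Hd}$ satisfies
\[
|p'(t)|\leq\|u(t)\|_{L^4}^3\|\Delta U(t)\varphi_R\|_{L^4}\ls R^{-5/4},\qquad t\geq0 .
\]
The contribution of $r(t)$ to $p(t)$ is $O(R^{-1/2})$. Hence $p(0)=4\pi^2\|g_0\|_{L^2}^2+O(R^{-1/2})$. At $t=kR$, the last term of \eqref{eq:tail} contributes only for directions with $x(t)\cdot\om\geq t-3R$. By \eqref{eq:lip} these form a set of area at most $C/k$ when $R$ and $k$ are large. Letting $R\to\infty$ we obtain
\[
\|g_0\|_{L^2}^2\ls\sup_{|Z|\leq C/k}\|g_0\|_{L^2(Z)} .
\]
The claim follows as $k\to\infty$.

Thus $u(0)\in L^2$. The charge is conserved by \eqref{eq:loc}, so after scaling $u\in\Cr_1$. For any $u\in\Cr_1$ we have $g_t=0$ for all $t$. Then \eqref{eq:a} and Lemma \ref{lem:tail} give $\lam(t)\approx1$ and the bound in $\dot H^{-1/4}$.

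If \eqref{eq:V} failed for every $T_0$, Proposition \ref{pro:ps} would produce an element of $\Cr$ with $V=0$ for $t\geq0$. It would be a free wave for $t\geq0$, contradicting Theorem \ref{thm:lin}.

Finally let $t_1<t_2$ and $d=|x(t_2)-x(t_1)|$, and choose $\om$ with $(x(t_2)-x(t_1))\cdot\om=d$. By \eqref{eq:lip}, the cylinders in \eqref{eq:V} with $t_1\leq t\leq t_2$ lie in a slab on which $x\cdot\om-t$ ranges over an interval of length $t_2-t_1-d+C$. Since $|V(u)|\leq2|u||\Pi_{-\om}u|$, each cylinder contributes $\gs1$ to $\iint|\Pi_{-\om}u|^2$. So \eqref{eq:flux} gives $t_2-t_1\ls t_2-t_1-d+C$, which is \eqref{eq:sub}.
\end{proof}

\section{Decay and regularity}\label{sect:decay}
The goal of this section is the following result.

\begin{pro}\label{pro:reg}
Every $u\in\Cr_1$ is bounded in $H^2$, and $|u(t,x)|\ls\la x-x(t)\ra^{-1}$. For $R\geq1$, on the set $|x-x(t)|\geq R$ we have
\begin{equation}\label{eq:decay}
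\|u(t)\|_{L^2}\ls R^{-1/8},\qquad\|\nabla u(t)\|_{L^2}+\|\nabla^2u(t)\|_{L^2}\ls R^{-1}.
\end{equation}
\end{pro}

We use two lemmas on differences of elements of $\Cr_1$. By \eqref{eq:a} and \eqref{eq:b} there are $\delta_0,C_0>0$ with the following property: if $u,\tilde u\in\Cr_1$ and $\|\tilde u(t)-u(t)\|_{H^1}\leq\delta_0$, then their centres at time $t$ are at distance at most $C_0$. Below, $x(t)$ is the centre of $u$, and $w_R(t)=\chi_R(\cdot-x(t))w(t)$.

\begin{lem}\label{lem:ext}
Let $u,\tilde u\in\Cr_1$ and $R\geq1$. Let $w=u$ or $w=\tilde u-u$, and put $m=\sup_{[t-R,t]}\|w\|_{H^1}$. In the second case assume that $m\leq\delta_0$. Then $\|w_R(t)\|_{\Hd}\ls m/R$.
\end{lem}

\begin{lem}\label{lem:contr}
There are $T,\delta>0$ with the following property. Let $u,\tilde u\in\Cr_1$, $w=\tilde u-u$ and $m=\sup_{[-2T,0]}\|w\|_{H^1}\leq\delta$. Then
\[
\|w(0)\|_{H^1}\leq\tfrac12m+C_u\|w(0)\|_{L^2}.
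\]
The constant $C_u$ can be chosen uniformly when $u(0)$ ranges over a compact subset of $\{u(0):u\in\Cr_1\}\subset H^1$, up to translations.
\end{lem}

Estimates of the second kind are familiar from the regularity theory of attractors, see \cite{HR}. We show how the lemmas imply the proposition, and prove them afterwards.

\begin{proof}[Proof of Proposition \ref{pro:reg}]
The bound for $\nabla u$ in \eqref{eq:decay} is Lemma \ref{lem:ext}. With $x(t)=0$, it implies by interpolation
\[
\|\chi_Ru\|_{L^2}^2\leq\|u\|_{\dot H^{-1/4}}\|\chi_R^2u\|_{\dot H^{1/4}}\ls R^{-1/4}.
\]

Next we prove compactness. Let $u_n\in\Cr_1$ be centred at the origin at $t=0$. By Proposition \ref{pro:ps} and the last bound, $u_n(t)\rightharpoonup u(t)$ with $u\in\Cr_1$, and $w_n=u_n-u\to0$ in $L^2$ at $t=0$. By \eqref{eq:c} and Proposition \ref{pro:loc} iii), $w_n\to0$ in $L^2$ locally uniformly in time. Suppose that $\|w_n(0)\|_{H^1}\geq\delta'$, where $0<\delta'\leq\delta$.

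By the definition of $A_c$ we have $\sup_{t<0}\|u(t)\|_{\Hd}=A_c$. Weak convergence gives
\[
\limsup_n\|w_n(t)\|_{\Hd}^2\leq A_c^2-\|u(t)\|_{\Hd}^2 .
\]
Using \eqref{eq:c} and Proposition \ref{pro:loc} iii) again, we can therefore choose $t_1<0$ such that $\|w_n\|_{H^1}<\delta'$ on $[t_1-2T,t_1]$ for large $n$. Let $s_n\in(t_1,0]$ be the first time at which $\|w_n\|_{H^1}=\delta'$. The set $u([t_1,0])$ is compact, so Lemma \ref{lem:contr} at time $s_n$ gives $\delta'\leq\delta'/2+o(1)$. This is absurd. Hence $u_n(0)\to u(0)$ in $H^1$.

Consequently $C_u$ is uniform on $\Cr_1$. Moreover, for $\tilde u=u(\cdot,\cdot+h)$ and small $h\in\R^3$, we have $m=\sup_\R\|\tilde u-u\|_{H^1}\leq\min(\delta,\delta_0)$. Lemma \ref{lem:contr} gives $m\leq m/2+C|h|$, so $u$ is bounded in $H^2$. Lemma \ref{lem:ext} for the same difference gives the bound for $\nabla^2u$ in \eqref{eq:decay}. The pointwise bound follows from $\|f\|_{L^\infty}^2\ls\|\nabla f\|_{L^2}\|\nabla^2f\|_{L^2}$, applied to $u$ and to $u_R$.
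\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ext}]
It suffices to consider dyadic radii. Let $e(r)$ be the supremum of $\|\chi_r(\cdot-y)u(t)\|_{\Hd}$ over $u\in\Cr_1$, $t\in\R$ and $|y-x(t)|\leq C_0$. By \eqref{eq:b}, $e(r)\to0$. Put
\[
q(R)=1+\sum_{1\leq r\leq R}r\,e(r)^2,
\]
where the sum is over dyadic $r$. Let $R_0$ be a large constant and let $R_0\leq r\leq R$. All times below lie in the interval on which $m$ is measured.

Apply Lemma \ref{lem:norad} to $u$ and $\tilde u$, and use \eqref{eq:tri2}. This shows that the $L^2$ norm of $G_{w(t)}$ on $|s-x(t)\cdot\om|>2r$ is $\ls e(r)^2m$. Taking $x(t)=0$ for the moment, we obtain
\[
\|\min(|s|,r)G_{w(t)}\|_{L^2}\ls m\,q(r).
\]
Split the profile at $|s|=r$. Use \eqref{eq:dil} for the inner part and Hardy's inequality for the outer part. This gives $\|(x\cdot\nabla+1)w\|_{L^2(B_{16r})}\ls mq(r)$. For $\zeta=1-\chi_r$ or $\zeta=1-\chi_{8r}^2$, the profile of $\zeta w$ has compact support, and \eqref{eq:dil} yields $\|sG_{\zeta w}\|_{L^2}\ls mq(r)$. Hence
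\begin{equation}\label{eq:conc}
\big\|\min(|s-x(t)\cdot\om|,r)\,G_f\big\|_{L^2}\ls m\,q(r)
\end{equation}
for $f=w_r(t)$ and for $f=\chi_{8r}^2(\cdot-x(t))w(t)$.

We now compare two times. Put
\[
\phi=\chi_{8r}^2(\cdot-x(t))w(t),\qquad\phi'=U(r)w_r(t-r),
\]
and let $a=\|w_{8r}(t)\|_{\Hd}$, $b=\|w_r(t-r)\|_{\Hd}$. Then $\|\phi\|_{\Hd}\ls a$ and
\[
a^2=(\phi,w(t))_{\Hd}+O(m^2r^{-2}).
\]
On the support of $\phi$, the solutions $u,\tilde u$ agree with the small solutions obtained by cutting them off at time $t-r$ and radius $r$. By \eqref{eq:tri2},
\[
(\phi,w(t))_{\Hd}=(\phi,\phi')_{\Hd}+O(e(r)^2ma).
\]
By \eqref{eq:conc}, the profile of $\phi$ is concentrated near $s=x(t)\cdot\om$, and that of $\phi'$ near $s=x(t-r)\cdot\om+r$. By \eqref{eq:sub} these two values differ by $\gs r$ for every $\om$. So the sum of the two weights is $\gs r$ everywhere, and
\[
|(\phi,\phi')_{\Hd}|\ls\mu(a+b),\qquad\mu=m\,q(r)/r .
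\]
Altogether $a^2\ls\mu(a+b)+\mu^2$, which implies $a\leq b/16+C\mu$.

We iterate this with $r=R/8,R/64,\dots$, down to $R_0$. The total time elapsed is less than $R$, and we obtain $\|w_R(t)\|_{\Hd}\ls m\,q(R)/R$.

It remains to show that $q$ is bounded. The case $w=u$ gives $Re(R)\ls q(R)$, hence $q(2R)\leq q(R)+Ce(2R)q(2R)$. Since $e\to0$, it follows that $q(R)\ls R^{1/4}$. Then $e(R)\ls R^{-3/4}$, and the sum defining $q$ converges.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:contr}]
Assume that $|x(0)|\leq C_0$. We choose $R$ large, then $T$ large, and then $\delta\leq\delta_0$ small, all independently of $u$. By Lemma \ref{lem:ext}, the $L^2$ norm of $\nabla w(0)$ outside $B_R$ is $\ls m/R$. We estimate the part inside $B_R$ by duality.

By Proposition \ref{pro:loc} iii) and iv), there is a solution $a$ with Schwartz data such that $\|a-u\|_{S^1([-T,0])}<\delta$. It is bounded in $H^2\subset L^\infty$, so by the usual energy estimates it is smooth with bounded derivatives. Let $\mathcal B=3F(a,a,\cdot)$, a real linear map on $\C^4$ depending on $(t,x)$. Then
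\[
Lw=\mathcal Bw+h,\qquad h=3F(u+a,u-a,w)+3F(u,w,w)+F(w).
\]
By \eqref{eq:c} we have $\|w\|_{S^1([-T,0])}\leq C(T)m$.

Let $0\leq\eta\leq1$ be smooth, with $\eta=1$ for $|x|\geq|t|-R-1$ and $\eta=0$ for $|x|\leq|t|-R-2$. We claim that
\begin{equation}\label{eq:eta}
\|\eta a\|_{X([-T,0])}\leq C(R),\quad\text{independently of }T .
\end{equation}
It is enough to prove this for $\eta u$. On $[-T_1,0]$, with $T_1=T_1(R)$, it follows from \eqref{eq:c}. If $|t|\approx2^k\geq T_1$, then $|x-x(t)|\gs2^k$ on the support of $\eta$, by \eqref{eq:sub}. Cut this dyadic time interval into $O(1)$ short pieces. On each piece, by Lemma \ref{lem:ext} and finite speed of propagation, $u$ agrees on the support of $\eta$ with a solution of size $O(2^{-k})$. Summing over $k$ proves \eqref{eq:eta}.

Let $\varphi(0)$ be supported in $B_R$ with $\|\varphi(0)\|_{L^2}\leq1$, and solve
\[
L\varphi=-\eta^2\mathcal B^*\varphi\quad\text{on }[-T,0].
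\]
The right hand side of \eqref{eq:null} is symmetric in $\phi$ and $\zeta$. Hence the first bound in \eqref{eq:tri2} also holds for the real adjoint, and \eqref{eq:eta} gives $\|\varphi\|_{S^0}\leq C(R)$.

Applying $\partial_t-\al\cdot\nabla$ shows that $\varphi$ solves a system with principal part $\partial_t^2-\Delta$ and smooth coefficients. Its singularities therefore propagate along null lines \cite{De}. A null line through a point with $|x|<|t|-R$ meets $t=0$ outside $\overline{B_R}$, where $\varphi$ vanishes. So $\varphi$ is smooth in $|x|<|t|-R$. By the closed graph theorem, its $C^1$ norm on the support of $1-\eta^2$ is at most $C(a,R,T)$.

Now
\[
\frac d{dt}(\partial_kw,\varphi)=(\partial_kh,\varphi)+((\partial_k\mathcal B)w,\varphi)+(\partial_kw,(1-\eta^2)\mathcal B^*\varphi).
\]
By \eqref{eq:null} and \eqref{eq:bil}, the time integral of the first term is at most $C(R,T)\delta m$. The other two terms are at most $C(a,R,T)\|w(t)\|_{L^2}$, after an integration by parts in the last one. At $t=-T$ we write $\varphi=\eta^2\varphi+(1-\eta^2)\varphi$. The second piece is again treated by parts. The first is supported at distance $\gs T$ from $x(-T)$, so by Lemma \ref{lem:ext} it contributes at most $C(R)m/T$. Since $\|w(t)\|_{L^2}\leq C(T)\|w(0)\|_{L^2}$, we arrive at
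\[
\|w(0)\|_{H^1}\leq\Big(\frac CR+\frac{C(R)}T+C(R,T)\delta\Big)m+C(a,R,T)\|w(0)\|_{L^2}.
\]
With the stated order of choices the bracket is at most $\frac12$. The same $a$ and $\eta$ serve for all elements of $\Cr_1$ with data near $u(0)$, which gives the uniformity.
\end{proof}

\section{Rigidity}\label{sect:rigid}
We now show that the solutions described in Proposition \ref{pro:reg} cannot exist. Let $u\in\Cr_1$, $V=V(u)$, and
\[
d=\re\la-i\al\cdot\nabla u,u\ra,\qquad p_k=\re\la-i\partial_ku,u\ra .
\]
The equation gives the local conservation laws
\begin{equation}\label{eq:cons}
\begin{split}
\partial_t(d-\tfrac12V^2)+\partial_l\re\la i\al^l\partial_tu,u\ra&=0,\\
\partial_tp_k+\partial_l\re\la-i\al^l\partial_ku,u\ra&=\tfrac12\partial_k(V^2).
\end{split}
\end{equation}
Thus $\mathcal E=\int(d-\frac12V^2)\,dx$ and $\mathcal P=\int p\,dx$ are constant.

\begin{lem}\label{lem:line}
There is $v\in\R^3$ with $|v|<1$ such that $x(t)=vt+O(1)$.
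\end{lem}
\begin{proof}
By Proposition \ref{pro:reg}, $\int|x-x(t)|(|u||\nabla u|+|u|^4)\,dx\ls1$. The anticommutation relations give $\int\re\la i\al^l\partial_tu,u\ra\,dx=\mathcal P_l$. Multiplying \eqref{eq:cons} by $x$ and integrating, we find
\[
\frac d{dt}\int x\,(d-\tfrac12V^2)\,dx=\mathcal P,\qquad\frac d{dt}\int x\cdot p\,dx=\mathcal E-\int V^2\,dx .
\]
Hence
\[
\mathcal Ex(t)=\mathcal Pt+O(1),\qquad x(t)\cdot\mathcal P=\mathcal Et-\int_0^t\!\!\int V^2\,dx\,dt'+O(1).
\]
If $\mathcal E=0$, then $\mathcal P=0$ and $\iint V^2<\infty$, contradicting \eqref{eq:V}. So we can take $v=\mathcal P/\mathcal E$, and $|v|\leq v_0$ by \eqref{eq:sub}.
\end{proof}

The last tool is a Carleman estimate which is uniform in the time frequency. For $N\geq0$ and $r=|x|$ let
\[
\rho_N=r(1+r)^N,\qquad b_N=r\rho_N'/\rho_N=1+\frac{Nr}{1+r}.
\]

\begin{lem}\label{lem:carl}
Let $N>0$, $\tau\in\R\setminus\{0\}$ and $w\in H^1(\R^3)$. Then, with an absolute constant,
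\[
N\int\frac{r\rho_N^2}{(1+r)^2}\Big(|\nabla w|^2+\tau^2|w|^2+\frac{b_N^2}{r^2}|w|^2\Big)dx\ls\int r^2\rho_N^2\,|(\Delta+\tau^2)w|^2\,dx .
\]
\end{lem}

The left hand side is not assumed to be finite. This is where $\tau\neq0$ is needed. The proof is given in Appendix \ref{app:carleman}.

\begin{proof}[Proof of Theorem \ref{thm:X}]
\underline{Step 1: The rest frame.} The equation is Lorentz covariant. We apply the boost which maps the line of Lemma \ref{lem:line} to the time axis, and call the resulting $H^2_{loc}(\R^4)$ solution $u$ again. For all $t$ and $R\geq1$ it satisfies
\begin{equation}\label{eq:rest}
\begin{gathered}
|u(t,x)|\ls\la x\ra^{-1},\qquad\int_t^{t+C}\!\!\int_{B_C}|u|^2\gs1,\\
\|\partial^ku(t)\|_{L^2(\la x\ra\approx R)}\ls R^{-1},\qquad k=1,2 .
\end{gathered}
\end{equation}
The first two bounds follow from Proposition \ref{pro:reg} and \eqref{eq:a}. For the third, Proposition \ref{pro:reg} and the equation show that in the original frame $\partial^ku=O(R^{-1})$ and $\partial^kF(u)=O(R^{-3})$ in $L^2_x$, at distance $\approx R$ from the line. In the new frame these bounds hold in the mean square over time intervals of length $R$. The energy inequality for $L$, applied to $\partial^ku$ times a cutoff to the annulus, then gives the bound at every time.

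\underline{Step 2: A stationary limit.} Let $\Omega$ be the closure in $H^1_{loc}(\R^4)$ of the set of time translates of $u$. It is a compact metric space of solutions satisfying \eqref{eq:rest}, and time translation is a continuous flow on it. By the Krylov-Bogolyubov theorem it carries an invariant probability measure. We denote the expectation by $\mathbb E$, and now let $u$ stand for the variable in $\Omega$.

The function $w=\partial_tu$ satisfies $(\partial_t^2-\Delta)w=(\partial_t-\al\cdot\nabla)\partial_tF(u)$. Hence
\[
|(\partial_t^2-\Delta)w|\ls|u|^2|\partial w|+|u||\partial u||w| .
\]
Define
\[
Q(N)=\mathbb E\int\frac{r\rho_N^2}{(1+r)^2}\Big(|\nabla w|^2+|\partial_tw|^2+\frac{b_N^2}{r^2}|w|^2\Big)dx .
\]
This quantity is independent of $t$ and increasing in $N$. By \eqref{eq:rest}, $Q(0)<\infty$.

On each dyadic annulus $r\approx R$, $R\in2^{\mathbb Z}$, the bounds \eqref{eq:rest} give
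\[
\|u\|_{L^\infty}^2+\|u\|_{L^\infty}\|\partial u\|_{L^3}\ls(1+R)^{-2}.
\]
We apply Sobolev's inequality to $\rho_Nw$ on each annulus. For $N\geq\frac12$ this yields, with constants independent of $N$,
\begin{equation}\label{eq:rhs}
\begin{split}
\mathbb E\int r^2\rho_N^2|(\partial_t^2-\Delta)w|^2dx
&\ls\mathbb E\int\frac{r^2\rho_N^2}{(1+r)^4}\Big(|\partial w|^2+\frac{b_N^2}{r^2}|w|^2\Big)dx\\
&\ls Q(N-\tfrac12).
\end{split}
\end{equation}

Time translation is a strongly continuous unitary group on $L^2(\Omega)$. By the spectral theorem, $L^2(\Omega)$ is unitarily equivalent to a space $L^2(Z,dy)$ on which this group acts as multiplication by $e^{it\tau(y)}$. Under this equivalence $u(t,x)$ becomes $e^{it\tau(y)}\hat u(x,y)$. Thus $w$ corresponds to $\hat w=i\tau\hat u$, which vanishes where $\tau(y)=0$. Also $\partial_tw$ corresponds to $i\tau\hat w$, and $(\partial_t^2-\Delta)w$ corresponds to $-(\Delta+\tau^2)\hat w$.

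By \eqref{eq:rest}, $\hat w(\cdot,y)\in H^1$ for almost every $y$. Apply Lemma \ref{lem:carl} where $\tau(y)\neq0$, integrate in $y$, and use \eqref{eq:rhs}. The result is
\[
N\,Q(N)\leq C\,Q(N-\tfrac12).
\]
By induction $Q(N)<\infty$ for all $N$. Since $Q$ is increasing, taking $N>C$ gives $Q(N)=0$. Hence almost every $u\in\Omega$ is independent of time.

\underline{Step 3: The Pohozaev identity.} Let $u\in\Omega$ be independent of time. The equation gives $d=V^2$. Test the second law in \eqref{eq:cons} with $x_k(1-\chi_R)$. By \eqref{eq:rest} the cutoff errors are $O(R^{-1/2})$, so $\int d\,dx=\frac32\int V^2\,dx$. Therefore $V=0$. Then $u$ is harmonic and decays at infinity, so $u=0$. This contradicts the lower bound in \eqref{eq:rest}. We conclude that $A_c=\infty$.
\end{proof}

\appendix
\section{Proof of the Carleman estimate}\label{app:carleman}
We prove Lemma \ref{lem:carl} by the classical commutator method, compare \cite{Ag,KT2}. We drop the index $N$ and assume that the right hand side is finite. By orthogonality, we may assume that $w$ is a function $w(r)$ times a spherical harmonic of degree $\ell$.

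Put $r=e^s$, $y=\rho r^{1/2}w$ and $\nu=\ell+\frac12$. Dots denote derivatives in $s$. Then $\rho r^{5/2}(\Delta+\tau^2)w=Py$, where $P=P_1+P_2$ and
\[
P_1=\partial_s^2+b^2-\nu^2+\tau^2r^2,\qquad P_2=-2b\,\partial_s-\dot b .
\]
The right hand side in the lemma equals $\|Py\|^2_{L^2(ds)}$.

We first check that $y,\dot y\in L^2(ds)$. Near $s=-\infty$ this follows from $w\in H^1$. For $r\geq1$, the function $z=rw$ solves
\[
z''+(\tau^2-\ell(\ell+1)r^{-2})z=h,\qquad r^{N+2}h\in L^2(dr).
\]
The function $H=(|z'|^2+\tau^2|z|^2)^{1/2}$ lies in $L^2(dr)$. Since $\tau\neq0$, it satisfies $|H'|\leq C_{\ell,\tau}r^{-2}H+|h|$. Gronwall's inequality gives $H(r)\leq C_{\ell,\tau}\int_r^\infty|h|$, and Hardy's inequality gives $r^{N+1}H\in L^2(dr)$. This proves the claim.

It follows that $[P,\zeta(s/n)]y\to0$ in $L^2$ for a cutoff $\zeta\in C_c^\infty(\R)$. By Fatou's lemma we may therefore assume that $y$ has compact support. Integration by parts gives
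\begin{align*}
\|Py\|^2={}&\|P_1y\|^2+\|P_2y\|^2\\
&+\int\Big(4\dot b|\dot y|^2+(4b^2\dot b-\dddot b+4b\tau^2r^2)|y|^2\Big)ds .
\end{align*}
Here $b\geq1$, $\dot b=Nr(1+r)^{-2}\leq b$, and $\dddot b=\dot b\,(1-6r(1+r)^{-2})$, so $|\dddot b|\leq\dot b$. Hence
\[
\|P_1y\|^2+\int\dot b\,\big(|\dot y|^2+b^2|y|^2+\tau^2r^2|y|^2\big)ds\leq\|Py\|^2 .
\]
Pairing $P_1y$ with $\dot by$ gives
\[
\int\dot b\,\nu^2|y|^2ds\leq\int\dot b\,(b^2+\tau^2r^2+1)|y|^2ds+\|P_1y\|\,\|\dot by\|\ls\|Py\|^2 .
\]
Since $\rho r^{3/2}\partial_rw=\dot y-(b+\frac12)y$, the last two estimates are the assertion of the lemma. \qed

\end{document}
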